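\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bX}{\mathbf X}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\begin{document}
\title{Noise sensitivity of percolation on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When is a connection event in bond percolation sensitive to a given, possibly vanishing, amount of noise? Sharp answers have been found one model at a time, notably for planar lattices and for the critical Erd\H{o}s--R\'enyi graph, from precise information on the critical window.

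We give a necessary and sufficient condition that holds on every finite graph, for all edge probabilities and all noise levels. The event is sensitive if and only if, outside a set of small probability, no single edge of the common core of the two configurations has a noticeable effect on its conditional probability. In particular, the covariance before and after the noise is at most $C\,\P(\text{some edge is pivotal in both})^c$ for absolute constants $c,C>0$. Thus chaos of the pivotal set implies noise sensitivity, an implication that fails for general monotone functions.

We deduce that on any sequence of graphs the rescaled component sizes, if tight in $\ell^2$-norm, decorrelate once no cluster of the core has a noticeable chance of joining a large component.
\end{abstract}
\maketitle

\section{Introduction}
A function of many independent bits is \emph{noise sensitive}, in the sense of Benjamini, Kalai and Schramm~\cite{BKS}, if resampling a small fraction of the bits makes it forget its value. In this paper the bits are edges. A \emph{network} is a finite graph $(V,E)$ with parameters $p_e\in[0,1)$ and $\epsilon_e\in[0,1]$ for $e\in E$. The configuration $\omega\subseteq E$ contains each edge $e$ independently with probability $p_e$, and $\omega^\epsilon$ is obtained by resampling each $e$ independently with probability $\epsilon_e$. A sequence of functions $F_n$ on such networks is noise sensitive if $\cov(F_n(\omega),F_n(\omega^\epsilon))\to0$.

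For $p_e\equiv\frac12$ and fixed noise, a monotone function is sensitive exactly when the sum of its squared influences vanishes~\cite{BKS}. Critical percolation is expected to feel a far smaller noise, comparable to the width of its critical window, and there this criterion no longer applies. The revealment theorem of Schramm and Steif~\cite{SS} does apply, but it is usually not sharp.

In the plane the sharp threshold was found by Garban, Pete and Schramm~\cite{GPS}, with a later proof by Tassion and Vanneuville~\cite{TV}. Both rest on the theory of arm events. For the critical random graph, following~\cite{LS,RS}, Lubetzky and Peled~\cite{LP} showed that component sizes decorrelate when $\epsilon\gg n^{-1/3}$. Their proof combines the concentration of subcritical susceptibilities with Aldous's theorem~\cite{Aldous} on the multiplicative coalescent. See also~\cite{IP} for the minimum spanning tree of the complete graph and~\cite{ABMT} for hierarchical lattices.

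The starting point of~\cite{LP} is that $\omega$ and $\omega^\epsilon$ can be built by adding two independent sprinklings to a \emph{common core} $\omega_0$. The core contains $e$ with probability $p_{0,e}$, and a sprinkling $\sigma$ contains it with probability $p_{1,e}$, where
\begin{equation}\label{eq:core}
p_{0,e}=\frac{p_e(1-\epsilon_e)}{1-\epsilon_ep_e}\,,\qquad p_{1,e}=\epsilon_ep_e\,.
\end{equation}
Then $F$ is sensitive if and only if $h(\omega_0)$ is concentrated, where
\[ h(\eta):=\E F(\eta\cup\sigma)\,.\]
The heuristic of~\cite{LS,LP} is that this happens once the core is subcritical. There are two ways in which it could fail.

First, a single edge of the core may matter. Join two copies of $K_n$ by a perfect matching, and take $p=2/n$ and $\epsilon=0.9$. The core has only logarithmic components. Yet with probability bounded away from $0$ it contains a matching edge, and that edge raises the chance that the two giants of $\omega$ are joined.

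Second, many small effects may add up, as they do for the majority function. In~\cite{LP} this is ruled out by estimates specific to the random graph. Our main result is that in percolation it never happens, whatever the graph and however small the noise.

Fix $k$ vertices, called \emph{terminals}. A \emph{connection function} is a map $F:2^E\to[0,1]$ that depends only on which pairs of terminals are connected. Crossing events are included, by contracting each of the two sides to a vertex. The \emph{pivotal set} of $F$ is
\[\cP(\omega)=\{e\in\omega:F(\omega\setminus e)\ne F(\omega)\}\,.\]
Say that $h$ is \emph{$\alpha$-Lipschitz off} a set $\cB$ of configurations if $|h(\eta)-h(\eta')|\le\alpha$ whenever $\eta,\eta'\notin\cB$ differ in one edge, and put
\[ \cL=\inf\big\{\alpha+\P(\omega_0\in\cB)\,:\ h\text{ is $\alpha$-Lipschitz off }\cB\big\}\,.\]

\begin{maintheorem}\label{thm:1}
There are absolute constants $c,C>0$ such that the following hold for every network and every connection function $F$ with $k$ terminals.
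\begin{enumerate}[(i)]
\item\label{it:char} $(\cL/5)^3\le\cov(F(\omega),F(\omega^\epsilon))\le Ck^4\cL^{c}$.
\item\label{it:chaos} $\cov(F(\omega),F(\omega^\epsilon))\le Ck^4\,\P\big(\cP(\omega)\cap\cP(\omega^\epsilon)\ne\emptyset\big)^{c}$.
\end{enumerate}
\end{maintheorem}

By Part~\eqref{it:char}, connection functions with boundedly many terminals are noise sensitive if and only if $\cL\to0$. The upper bound is a bounded differences inequality with no dependence on the number of variables: for a general $\alpha$-Lipschitz function the corresponding variance bound is $\alpha^2|E|$. Since $\epsilon_e$ may vary with $e$, the theorem also covers the resampling of an arbitrary set of edges. A necessary and sufficient condition for such selective noise was sought, in the plane, in~\cite[Rem.~8.6]{GPS}; ours differs from the one proposed there.

Part~\eqref{it:chaos} says that chaos, in the sense that the pivotal sets before and after the noise are disjoint, implies noise sensitivity. The usual covariance formula (see~\cite{Chatterjee,TV}, and~\cite{BO} for Poisson models) involves instead the \emph{expected size} of their intersection. The distinction matters. For majority on $n$ bits with $\epsilon=\frac12$, the pivotal sets meet with probability $O(1/n)$ while the covariance is of order $1$. For other ways in which pivotality and stability can part company, see Galicza~\cite{Galicza}.

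The proof has two steps. The first is to expose the core one edge at a time, always choosing the edge that is currently \emph{least} influential. We show that a power saving over the square-root bound on total influence makes the increments of the resulting martingale square-summable, uniformly in the size of the network. All but a bounded total weight of edges can then be exposed at almost no cost in variance, and the remaining edges are handled by the Lipschitz condition. This is in the spirit of the ``it ain't over till it's over'' theorems; see~\cite{EWW}, where the variables are exposed in a random order.

The second step supplies the power saving: a Poisson network with $m$ edges on average has $O(m^{1/2-\gamma})$ pivotal edges on average. The bound $O(\sqrt m)$ goes back to Moore and Shannon~\cite{MS}. It was improved for read-once formulas by Boppana~\cite{Boppana}; see Dubiner and Zwick~\cite{DZ} for networks. Our argument draws on the two-cluster estimate of Aizenman, Kesten and Newman~\cite{AKN}, in the ghost field form due to Hutchcroft~\cite{Hutchcroft}.

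Our second result concerns component sizes. Let $\cC_j$ be the $j$-th largest component and $\cC(v)$ the component of $v$. Given a sequence of networks and scales $K_n>0$, write $\bX_n=K_n^{-1}(|\cC_1|,|\cC_2|,\ldots)$.

\begin{maintheorem}\label{thm:2}
Suppose that $\|\bX_n(\omega)\|_2$ is tight and that, for every fixed $\theta>0$,
\begin{equation}\label{eq:nohub}
\max_{v}\ \P\big(|\cC(v)|\ge\theta K_n\text{ in }\omega\mid\omega_0\big)\xrightarrow{\,\mathrm p\,}0\,.
\end{equation}
Then $\cov(g(\bX_n(\omega)),g'(\bX_n(\omega^\epsilon)))\to0$ for all bounded continuous functions $g,g'$ of finitely many coordinates. In particular, if $\bX_n(\omega)$ converges in distribution in $\ell^2$, then $(\bX_n(\omega),\bX_n(\omega^\epsilon))$ converges to two independent copies of the limit.
\end{maintheorem}

In~\cite{LP} the core is shown to satisfy Aldous's three conditions. Two of them are concentration estimates, and the third, $x_{\max}/\sigma_2\to0$, says that no single cluster matters. Condition~\eqref{eq:nohub} is the counterpart of the third on a general graph, and Theorem~\ref{thm:2} shows that nothing like the other two is needed. As an illustration, the sensitivity half of~\cite[Thm.~1]{LP} extends to dense graphs with no symmetry, no spectral gap and no scaling limit.

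\begin{maincorollary}\label{cor:dense}
Consider networks on $n$ vertices with $p_{xy}\le D/n$ for a fixed $D$, and uniform noise $\epsilon$ with $\epsilon^3n\to\infty$. Suppose that the matrix $(p_{xy})$ has operator norm at most $1+o(\epsilon)$, and that $\|\bX_n(\omega)\|_2$ is tight for $K_n=n^{2/3}$. Then the conclusion of Theorem~\ref{thm:2} holds.
\end{maincorollary}

Our exponent $c$ is very small. Also, Theorem~\ref{thm:1} does not by itself identify the noise threshold with the critical window on $\mathbb Z^d$ in intermediate dimensions. It reduces that question to whether pivotal edges survive the noise, which we do not settle.

Section~\ref{sec:greedy} contains the martingale argument, which applies to general functions. Section~\ref{sec:pivotal} bounds the number of pivotal edges. Theorem~\ref{thm:1} is proved in Section~\ref{sec:thm1}, and Theorem~\ref{thm:2} and its corollary in Section~\ref{sec:thm2}.

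\section{Conditional variance and the least influential bit}\label{sec:greedy}
Let $\omega_0,\sigma,\sigma'$ be independent, with $\sigma'$ distributed as $\sigma$. By~\eqref{eq:core}, an edge $e$ lies in $\omega_0\cup\sigma$ with probability $p_e$, and in both $\omega_0\cup\sigma$ and $\omega_0\cup\sigma'$ with probability $p_e(1-\epsilon_e+\epsilon_ep_e)$. So, as in~\cite[\S2]{LP}, we may take $(\omega,\omega^\epsilon)=(\omega_0\cup\sigma,\omega_0\cup\sigma')$, and for all functions $F,F'$,
\begin{equation}\label{eq:cov}
\cov(F(\omega),F'(\omega^\epsilon))=\cov\big(\E[F(\omega)\mid\omega_0],\,\E[F'(\omega)\mid\omega_0]\big)\,.
\end{equation}

To bound such conditional variances, let $x_1,\ldots,x_N$ be independent bits with means $\pi_i\in(0,\frac12]$, and write $\pi(S)=\sum_{i\in S}\pi_i$. Let $\partial_if$ be the value of $f$ with $x_i$ set to $1$ minus its value with $x_i$ set to $0$.

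\begin{proposition}\label{prop:greedy}
Let $f:\{0,1\}^N\to[0,1]$, $A\ge1$ and $0<\gamma\le\frac12$. Suppose that for every $S\subseteq[N]$ and every assignment $z$ to the bits outside $S$,
\begin{equation}\label{eq:hered}
\sum_{i\in S}\pi_i\,\big|\E[\partial_if\mid x_{S^c}=z]\big|\le A\,\pi(S)^{1/2-\gamma}\,.
\end{equation}
If $f$ is $\alpha$-Lipschitz off $\cB$, then $\var f\le(5A^2/\gamma)\,(\alpha+\P(\cB))^{\gamma/2}$.
\end{proposition}

\begin{proof}
Fix $m\ge1$ and expose bits one at a time. Let $\cF_j$ be the information after $j$ steps, $S_j$ the set of unexposed indices, and $w_j=\pi(S_j)$. Given $\cF_j$, the unexposed bits have their original product law. As long as $w_j>m$, expose a bit $i\in S_j$ that minimizes $|\E[\partial_if\mid\cF_j]|$. A minimum is at most a weighted average, so~\eqref{eq:hered} gives
\[|\E[\partial_if\mid\cF_j]|\le Aw_j^{-1/2-\gamma}\,.\]
The martingale $\E[f\mid\cF_j]$ changes by $(x_i-\pi_i)\E[\partial_if\mid\cF_j]$ in this step. The conditional variance of the increment is therefore at most
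\[ A^2\pi_iw_j^{-1-2\gamma}\le A^2\int_{w_{j+1}}^{w_j}w^{-1-2\gamma}\,dw\,.\]
Let $\tau$ be the first time at which $w_\tau\le m$. If $\tau>0$ then $w_\tau\ge m/2$. Summing over the steps,
\begin{equation}\label{eq:early}
\var\big(\E[f\mid\cF_\tau]\big)\le A^2m^{-2\gamma}/\gamma\,.
\end{equation}

For the remaining bits, the Efron--Stein inequality gives
\[\var(f\mid\cF_\tau)\le\sum_{i\in S_\tau}\pi_i(1-\pi_i)\,\E[(\partial_if)^2\mid\cF_\tau]\,.\]
We have $(\partial_if)^2\le\alpha^2+\one_\cB(x^{i,0})+\one_\cB(x^{i,1})$, where $x^{i,b}$ is $x$ with its $i$-th bit set to $b$. For $i\in S_\tau$,
\begin{align*}
(1-\pi_i)\,\E[\one_\cB(x^{i,0})\mid\cF_\tau]&\le\P(\cB\mid\cF_\tau)\,,\\
\pi_i\,\E[\one_\cB(x^{i,1})\mid\cF_\tau]&=\E[x_i\one_\cB\mid\cF_\tau]\,.
\end{align*}
The sum $R=\sum_{i\in S_\tau}x_i$ satisfies $\E R^2\le m+m^2\le2m^2$. By Cauchy--Schwarz,
\begin{equation}\label{eq:late}
\E\var(f\mid\cF_\tau)\le m\alpha^2+m\P(\cB)+\E[R\one_\cB]\le m\big(\alpha^2+3\sqrt{\P(\cB)}\big)\,.
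\end{equation}
Let $\Delta=\alpha+\P(\cB)$. The claim is trivial if $\Delta>1$, and follows by letting $m\to\infty$ if $\Delta=0$. Otherwise take $m=\Delta^{-1/4}$ and add~\eqref{eq:early} to~\eqref{eq:late}, obtaining $\var f\le A^2\Delta^{\gamma/2}/\gamma+4\Delta^{1/4}$.
\end{proof}

\section{Pivotal edges of a Poisson network}\label{sec:pivotal}
Consider a finite loopless multigraph with terminals $a\ne b$ and rates $r_e\ge0$. Write $r(S)=\sum_{e\in S}r_e$ and $m=r(E)$. The Poisson configuration of \emph{intensity} $\lambda$ has independent $\mathrm{Poisson}(\lambda r_e)$ numbers of copies of the edges $e$. Let $\xi$ have intensity $1$. A copy is \emph{pivotal} if $a$ and $b$ are connected in $\xi$ but not after that copy is removed. Let $N$ be the number of pivotal copies.

\begin{proposition}\label{prop:pivotal}
There are absolute constants $A_0\ge1$ and $\gamma\in(0,\frac1{20}]$ such that $\E N\le A_0m^{1/2-\gamma}$ for every such multigraph and all rates.
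\end{proposition}

The idea is to hide a fraction $t$ of the copies, and to use the rest to find a set of edges of total rate much smaller than $tm$ that contains a fixed proportion of the hidden pivotal copies. This leaves a smaller instance of the same problem. Throughout the section $C_0,C_1,\ldots$ are absolute constants.

\subsection{Three estimates on clusters}
Give each vertex the mass $\mu(v)=\sum_{e\ni v}r_e$, so that $\mu(V)=2m$. Independently of everything else, place \emph{marks} according to a Poisson process on $V\times(0,\infty)$ with intensity $\mu\otimes\mathrm{Leb}$, and call the second coordinate of a mark its height. For $\ell\ge1$, a vertex is \emph{$\ell$-marked} if it is a terminal or carries a mark of height at most $1/\ell$. A cluster, and each of its vertices, is \emph{$\ell$-anchored} if the cluster contains an $\ell$-marked vertex.

For the cluster $\cC$ of a given vertex, let $n$ be the number of copies in $\cC$, and let $\rho\le\mu(\cC)$ be the total rate of the edges with an endpoint in $\cC$. At intensity $\lambda$, the probability of each outcome of $\cC$ together with its copies is $\lambda^ne^{-\lambda\rho}$ times a factor that does not depend on $\lambda$. Comparing the intensities $\lambda$ and $u\lambda$ gives
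\begin{equation}\label{eq:tilt}
\E_\lambda\big[u^ne^{-(u-1)\lambda\rho}\big]=1\qquad\text{for all }u>0\,.
\end{equation}

In the first two lemmas, $\zeta,\zeta_1,\zeta_2$ are independent Poisson configurations of intensities $\lambda,s,s$, where
\begin{equation}\label{eq:range}
\tfrac12\le\lambda\le1\,,\qquad 16s\sqrt\ell\le1\,.
\end{equation}
Put $\zeta^+=\zeta\cup\zeta_1\cup\zeta_2$, and let ``anchored'' mean $\ell$-anchored. Fix a vertex $v$, let $\cC$ be its cluster in $\zeta$, and let $U$ be the event that $\cC$ is not anchored. Let $\Gamma$ be the set of vertices that are anchored in $\zeta^+$ after the vertices of $\cC$ are deleted, and let $I=I(\cC)$ be the total rate of the edges between $\cC$ and $\Gamma$.

\begin{lemma}\label{lem:interface}
$\E\big[e^{I/(8\sqrt\ell)};U\big]\le1$.
\end{lemma}
\begin{proof}
Let $\Gamma^*$ be the set of vertices anchored in $\zeta^+$, and let $W=\{v\notin\Gamma^*\}$. Then $W$ occurs exactly when $U$ does and $\zeta_1\cup\zeta_2$ has no copy between $\cC$ and $\Gamma$. In that case $\Gamma^*=\Gamma$. With $u=1+\ell^{-1/2}$, set
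\[ Y_1=u^{-n}e^{(1-1/u)\lambda\rho+\rho/\ell}\,,\qquad Y_2=u^ne^{-(u-1)\lambda(\rho-I)}\,.\]
Since $\P(U\mid\zeta)\le e^{-\rho/\ell}$, identity~\eqref{eq:tilt} with $1/u$ gives $\E[Y_1;W]\le1$.

Given $\Gamma^*$, the restriction of $\zeta$ to the edges with both endpoints outside $\Gamma^*$ keeps its Poisson law. On $W$, the set $\cC$ is the cluster of $v$ in this smaller graph, where the edges touching it have total rate $\rho-I$. Applying~\eqref{eq:tilt} there gives $\E[Y_2;W]\le1$.

As $u+1/u-2\le1/\ell$, we have $Y_1Y_2\ge e^{(u-1)\lambda I}\ge e^{I/(2\sqrt\ell)}$. By Cauchy--Schwarz,
\[ 1\ge\E\big[e^{I/(4\sqrt\ell)};W\big]=\E\big[e^{I/(4\sqrt\ell)-2sI};U\big]\,,\]
and the claim follows from~\eqref{eq:range}.
\end{proof}

Let $D_v$ be the event that $v$ is anchored in $\zeta^+$, but in neither $\zeta\cup\zeta_1$ nor $\zeta\cup\zeta_2$. Both additions are needed for this event, and we show that it is of second order in $s$.

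\begin{lemma}\label{lem:series}
$\P(D_v)\le C_0s^2\ell$ and $\E[I;D_v]\le C_0\sqrt\ell\,(s^2\ell)^{3/4}$.
\end{lemma}
\begin{proof}
Let $\psi(x)=\P_x(U)$ be the probability that $v$ is not anchored at intensity $x$. Let $D_v'$ be the event that $v$ is not anchored in $\zeta$, but is anchored in each of $\zeta\cup\zeta_1$ and $\zeta\cup\zeta_2$. Checking cases,
\begin{equation}\label{eq:second}
\psi(\lambda+2s)-2\psi(\lambda+s)+\psi(\lambda)=\P(D_v')-\P(D_v)\,.
\end{equation}
Differentiating the weights $x^ne^{-x\rho}$ gives
\[\psi'(x)=\E_x[n/x-\rho;U]\,,\qquad\psi''(x)=\E_x[(n/x-\rho)^2-n/x^2;U]\,.\]
Since $\psi'\le0$, we have $\E_x[n;U]\le x\E_x[\rho e^{-\rho/\ell}]\le x\ell$. Hence $\psi''(x)\ge-2\ell$ for $x\ge\frac12$, and the left side of~\eqref{eq:second} is at least $-2s^2\ell$.

On $D_v'$, each of $\zeta_1$ and $\zeta_2$ has a copy between $\cC$ and $\Gamma$. Therefore $\P(D_v')\le s^2\E[I^2;U]=O(s^2\ell)$ by Lemma~\ref{lem:interface}, which proves the first bound. For the second, $D_v\subseteq U$, so $\E[I;D_v]\le\E[I^4;U]^{1/4}\P(D_v)^{3/4}$, and Lemma~\ref{lem:interface} applies again.
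\end{proof}

The last estimate finds a bounded scale at which few anchored clusters merge. Set $Q=2^{24}$, and let $H_L(\lambda)$ be the expected number of $L$-anchored clusters at intensity $\lambda$.

\begin{lemma}\label{lem:scale}
For every $\delta>0$ there is $L_0$ such that, for every multigraph and all rates with $m>0$, some power $L\in[Q,L_0]$ of $Q$ satisfies
\[ H_L(1-L^{-1/2})-H_L(1)\le2+\delta m/L\,.\]
\end{lemma}
\begin{proof}
Let $Z$ be the mass of the cluster of a vertex drawn from $\mu/(2m)$, and let $g(z)=(1-e^{-z})/z$. Since at most two clusters contain a terminal,
\[ 0\le H_L(\lambda)-(2m/L)\,\E_\lambda g(Z/L)\le2\,.\]
Now fix $\lambda=1-L^{-1/2}$. The likelihood ratio of the cluster between intensities $\lambda$ and $1$ is $R_\lambda=\lambda^ne^{(1-\lambda)\rho}$. For $q>1$,
\[R_\lambda^q=R_{\lambda^q}\,e^{(\lambda^q-1+q(1-\lambda))\rho}\le R_{\lambda^q}\,e^{q^2\rho/(2L)}\,.\]
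By H\"older's inequality, every interval $J\subseteq[0,z]$ satisfies
\[\P_\lambda(Z\in J)\le\P_1(Z\in J)^{1-1/q}\,e^{qz/(2L)}\,.\]
Let $\Lambda\ge Q$ be a power of $Q$. Apply this bound with $(z,q)=(L/\Lambda,\sqrt\Lambda)$, using $y^{1-1/q}\le y+1/q$, and then with $(z,q)=(\Lambda L,2)$. We get
\begin{align*}
\P_\lambda(Z\le L/\Lambda)&\le\P_1(Z\le L/\Lambda)+2/\sqrt\Lambda\,,\\
\P_\lambda(L/\Lambda<Z\le\Lambda L)&\le e^\Lambda\,\P_1(L/\Lambda<Z\le\Lambda L)^{1/2}\,.
\end{align*}
As $1-z\le g(z)\le1\wedge z^{-1}$, it follows that
\[\E_\lambda g(Z/L)-\E_1g(Z/L)\le4/\sqrt\Lambda+e^\Lambda\,\P_1(L/\Lambda<Z\le\Lambda L)^{1/2}\,.\]
The intervals $(L/\Lambda,\Lambda L]$ for $L=\Lambda^2,\Lambda^4,\ldots,\Lambda^{2j}$ are disjoint, so one of them has $\P_1$-probability at most $1/j$. Choose $\Lambda$, and then $j$, large enough in terms of $\delta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pivotal}}
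We will choose a small $\kappa\le1/320$, and then a small $\delta\le1/6$. With $L_0$ from Lemma~\ref{lem:scale}, take $\gamma\in(0,\frac1{20}]$ such that $L_0^\gamma\le2$, and put $\beta=\frac12-\gamma$ and $m_0=L_0/\delta$.

Fix $M$, and let $A_*$ be the supremum of $\E N/m^\beta$ over all instances with $0<m\le M$. It is finite because $\E N\le m$, and for the same reason $\E N\le m_0m^\beta$ when $m\le m_0$. We will show that
\begin{equation}\label{eq:goal}
\E N\le\tfrac12A_*m^\beta\qquad\text{whenever }m_0<m\le M\,.
\end{equation}
This forces $A_*\le m_0$ for every $M$, which proves the proposition. Fix such an instance, and let $L$ be given by Lemma~\ref{lem:scale}.

\medskip\noindent\emph{The recursive step.}
Give the copies of $\xi$ independent uniform labels in $[0,1]$. Write $\xi_J$ for the copies with labels in $J$, and $\xi_{>t}=\xi_{(t,1]}$. Let $\cS\subseteq E$ be determined by the marks and the labeled copies of $\xi_{>t}$. Let $\mathcal T$ be a family of pivotal copies determined by $\xi$ and the marks.

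We say that $\cS$ \emph{catches $\mathcal T$ at level $t$} if the following holds for each $c\in\mathcal T$: given $\xi$ and the marks, the set $\cS$ computed from $\xi-c$ contains the edge of $c$ with probability at least $\frac18$. We claim that in this case
\begin{equation}\label{eq:catch}
\E|\mathcal T|\le(8/t)\,A_*\big(t\,\E r(\cS)\big)^\beta\,.
\end{equation}
Let $N'$ count the pivotal copies that have label at most $t$ and lie on an edge of $\cS$. The label of $c$ is at most $t$ with probability $t$, independently of the other labels, and then $\cS$ is the same for $\xi$ as for $\xi-c$. Hence $\E N'\ge t\,\E|\mathcal T|/8$.

Next condition on the marks, on $\xi_{>t}$ with its labels, and on all copies of edges outside $\cS$. Contract the known copies and discard loops. The unknown copies form a Poisson configuration of total rate at most $t\,r(\cS)\le M$, and $N'$ is its number of pivotal copies (or zero, if the terminals have merged). So $\E N'\le A_*\E[(t\,r(\cS))^\beta]$, and Jensen's inequality gives~\eqref{eq:catch}.

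\medskip\noindent\emph{Classifying the pivotal copies.}
Let $c$ be pivotal. Its endpoints lie in different clusters of $\xi-c$, each containing a terminal. For an endpoint $z$ and $\ell\in\{1,Q,Q^2,\ldots,L\}$, define
\[\varphi_{z,\ell}(t)=\P\big(z\text{ is $\ell$-anchored in }(\xi-c)_{>t}\mid\xi,\text{ marks}\big)\,.\]
This is nonincreasing in $t$ and tends to $1$ as $t\downarrow0$. Let $t_{z,\ell}$ be the largest $t\in\{\frac12,\frac14,\frac18,\ldots\}$ with $\varphi_{z,\ell}(t)\ge\frac34$. Choose a pair $(z,\ell)$ that minimizes $t_{z,\ell}\,\ell^{1/4}$, breaking ties by a fixed rule.

Call $c$ \emph{robust} if the minimum is at least $\kappa L^{-1/4}$. In that case both endpoints $z$ have $t_{z,L}\ge\kappa/\sqrt L$. Otherwise call $c$ \emph{fragile of type $(\ell,t)$}, where $t=t_{z,\ell}$ for the minimizing pair. Every fragile type satisfies
\begin{equation}\label{eq:w}
w:=t\sqrt\ell<\kappa\,(\ell/L)^{1/4}\,.
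\end{equation}

\medskip\noindent\emph{Robust copies.}
Let $\cS_t$ be the set of edges joining two distinct $L$-anchored clusters of $\xi_{>t}$. Adding a copy of such an edge lowers the number of anchored clusters by one, and adding any other copy leaves it unchanged. Thus $\E r(\cS_t)=-H_L'(1-t)$. By Lemma~\ref{lem:scale} and averaging, some $t\in[\kappa/(2\sqrt L),\kappa/\sqrt L]$ satisfies
\[ t\,\E r(\cS_t)\le2(2+\delta m/L)\le6\delta m/L\,,\]
where we used $m>m_0$. For a robust copy $c$, both endpoints are $L$-anchored in $(\xi-c)_{>t}$ with probability at least $\frac12$, and they are never connected there. So $\cS_t$ catches the robust copies at level $t$. By~\eqref{eq:catch}, their expected number is at most
\begin{equation}\label{eq:robust}
\frac{16\sqrt L}{\kappa}\,A_*\Big(\frac{6\delta m}L\Big)^\beta\le\frac{32}\kappa\,(6\delta)^{1/4}A_*m^\beta\,.
\end{equation}

\medskip\noindent\emph{Fragile copies.}
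Fix a type $(\ell,t)$ and set
\[\zeta_1=\xi_{(t,21t]}\,,\qquad\zeta_2=\xi_{(21t,41t]}\,,\qquad\zeta=\xi_{>41t}\,.\]
Then $\zeta^+=\xi_{>t}$. By~\eqref{eq:w}, the intensities $s=20t$ and $\lambda=1-41t$ satisfy~\eqref{eq:range}. Let $\cS$ be the set of edges whose endpoints can be named $x,y$ so that
\begin{enumerate}[(a)]
\item $x$ and $y$ lie in distinct $\ell$-anchored clusters of $\zeta^+$;
\item $x$ is $\ell$-anchored in neither $\zeta\cup\zeta_1$ nor $\zeta\cup\zeta_2$;
\item if $\ell>1$, then $x$ is $(\ell/Q)$-anchored in $\zeta$.
\end{enumerate}

We first check that $\cS$ catches the copies of this type at level $t$. Take such a copy $c$, let $x$ be its minimizing endpoint, and work in $\xi-c$. Minimality gives $t_{y,\ell}\ge t$, so (a) fails with probability at most $\frac12$. If $\ell>1$ it also gives $t_{x,\ell/Q}\ge Q^{1/4}t=64t$, so (c) fails with probability at most $\frac14$.

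For (b), each of $\zeta\cup\zeta_1$ and $\zeta\cup\zeta_2$ arises by deleting copies independently with probability $21t$. This deletion dominates the union of ten independent deletions with probability $2t$, and if $x$ stays anchored after their union then it stays anchored after each of them. (This is the amplification argument of~\cite{BT}.) Hence
\[\varphi_{x,\ell}(21t)\le\varphi_{x,\ell}(2t)^{10}<(3/4)^{10}<0.06\,.\]
Altogether (a)--(c) hold with probability at least $1-\frac12-\frac14-0.12>\frac18$.

We now bound $r(\cS)$. Consider an edge $xy\in\cS$, and let $\cC$ be the cluster of $x$ in $\zeta$. Then $D_x$ occurs. The cluster of $y$ in $\zeta^+$ avoids $\cC$, so the edge is counted in $I(\cC)$. If $\ell>1$, then (b) and (c) force $\cC$ to carry a mark of height in $(1/\ell,Q/\ell]$. Such marks are independent of $I(\cC)$ and $D_x$, and one is present with probability at most $Q\mu(\cC)/\ell$. Summing over the clusters and using Lemma~\ref{lem:series},
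\[\E r(\cS)\le\frac Q\ell\sum_v\mu(v)\,\E[I;D_v]\le C_1m\,\ell^{-1/2}w^{3/2}=C_1m\,t\,w^{1/2}\,.\]
If $\ell=1$, we use $I(\cC)\le\mu(\cC)$ instead. This gives $\E r(\cS)\le\sum_v\mu(v)\P(D_v)=O(mt^2)$, so the same bound holds.

By~\eqref{eq:catch}, the expected number of copies of type $(\ell,t)$ is at most
\[C_2\,t^{-2\gamma}w^{\beta/2}A_*m^\beta\le2C_2\,w^{1/8}A_*m^\beta\,.\]
Here we used $t^{-2\gamma}=\ell^\gamma w^{-2\gamma}\le2w^{-2\gamma}$ and $\beta/2-2\gamma\ge\frac18$. By~\eqref{eq:w}, the sums over $t$ and then over $\ell$ are geometric. The expected number of fragile copies is therefore at most
\begin{equation}\label{eq:fragile}
C_3\,\kappa^{1/8}A_*m^\beta\,.
\end{equation}
The constant $C_3$ does not depend on $\kappa$, $\delta$ or $\gamma$. Choose $\kappa$ so that~\eqref{eq:fragile} is at most $\frac14A_*m^\beta$, and then $\delta$ so that~\eqref{eq:robust} is as well. This proves~\eqref{eq:goal}.\qed

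\section{Proof of Theorem~\ref{thm:1}}\label{sec:thm1}
\subsection{The characterization: proof of Theorem~\ref{thm:1}, Part~(\ref{it:char})}
By~\eqref{eq:cov}, the covariance equals $v:=\var h(\omega_0)$. For every $\alpha>0$, the function $h$ is $\alpha$-Lipschitz off the set $\{|h-\E h(\omega_0)|>\alpha/2\}$, which has probability at most $4v/\alpha^2$. Taking $\alpha=v^{1/3}$, or $\alpha\downarrow0$ if $v=0$, gives $\cL\le5v^{1/3}$. This is the lower bound.

For the upper bound, replace each edge $e$ by finitely many parallel \emph{strands}. The strands $i$ are open independently with probabilities $\pi_i\in(0,\frac12]$, chosen so that some strand of $e$ is open with probability $p_{0,e}$. Let $\omega_0$ be the set of edges with an open strand, and let $f$ be $h(\omega_0)$ viewed as a function of the strands. Changing one strand changes at most one edge of $\omega_0$. So if $h$ is $\alpha$-Lipschitz off $\cB$, then $f$ is $\alpha$-Lipschitz off $\{\omega_0\in\cB\}$.

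It remains to verify~\eqref{eq:hered}. Fix a set $S$ of strands and the states of all the others. Since $F$ is a connection function with values in $[0,1]$,
\[\big|\E[\partial_if\mid x_{S^c}=z]\big|\le\sum_{\{a,b\}}J_i^{ab}\,.\]
Here the sum is over pairs of terminals, and $J_i^{ab}$ is the conditional probability that the state of strand $i$ decides whether $a$ and $b$ are connected by the open strands together with $\sigma$.

Fix $a,b$ and condition on $\sigma$ as well. Contract $\sigma$ and the open strands outside $S$, delete the closed ones, and discard loops. If $a$ and $b$ merge, then no strand decides their connection. Otherwise, give each remaining $i\in S$ a Poisson number of copies of mean $r_i=-\log(1-\pi_i)\in[\pi_i,2\pi_i]$, and regard it as open when it has a copy. It has exactly one copy with probability $r_i(1-\pi_i)\ge\pi_i/2$. If it also decides the connection, which is an independent event, then that copy is pivotal. Proposition~\ref{prop:pivotal} therefore gives
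\[\sum_{i\in S}\pi_iJ_i^{ab}\le2A_0\,(2\pi(S))^{1/2-\gamma}\,.\]
Thus~\eqref{eq:hered} holds with $A=2A_0k^2$, and Proposition~\ref{prop:greedy} yields $v\le(20A_0^2/\gamma)\,k^4\cL^{\gamma/2}$.\qed

\subsection{Chaos implies sensitivity: proof of Theorem~\ref{thm:1}, Part~(\ref{it:chaos})}
Let $P$ be the probability that the two pivotal sets meet. For $\alpha>0$, let $\cB$ consist of the configurations $\eta$ that contain an edge $e$ with $|h(\eta)-h(\eta\setminus e)|>\alpha$. Then $h$ is $\alpha$-Lipschitz off $\cB$.

For such $\eta$ and $e$, the configurations $\eta\cup\sigma$ and $(\eta\setminus e)\cup\sigma$ are either equal or differ only by the removal of $e$. Hence $\P(e\in\cP(\omega)\mid\omega_0=\eta)>\alpha$. Since $\omega$ and $\omega^\epsilon$ are i.i.d.\ given $\omega_0$, it follows that $P\ge\alpha^2\,\P(\omega_0\in\cB)$. Optimizing over $\alpha$ gives $\cL\le2P^{1/3}$, and Part~\eqref{it:char} completes the proof, after a change of constants.\qed

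\section{Proof of Theorem~\ref{thm:2}}\label{sec:thm2}
\subsection{Component sizes: proof of Theorem~\ref{thm:2}}
Write $\bX=\bX_n(\omega)=(X_j)_{j\ge1}$ and $K=K_n$. By~\eqref{eq:cov} and Cauchy--Schwarz, it suffices to show that $\var(\E[g(\bX)\mid\omega_0])\to0$. By tightness we may assume that $g$ takes values in $[0,1]$ and is Lipschitz in the supremum norm. We approximate $g(\bX)$ by a connection function.

Place an independent $\mathrm{Poisson}(\lambda/K)$ number of tokens on each vertex, and give each token a uniform color in $[q]$. Add $q$ terminals, and join a vertex to terminal $i$ if it carries a token of color $i$. The new edges are independent, and we give them noise parameter $1$, so that they are absent from the core. In the partition of the terminals into connected blocks, list the sizes of the blocks with at least two elements in decreasing order. Divide them by $\lambda$ and pad with zeros, obtaining a sequence $\mathbf Y$. Then $F=g(\mathbf Y)$ is a connection function with $q$ terminals.

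We claim that $\E|F-g(\bX)|$ can be made arbitrarily small, uniformly in $n$, by taking $\lambda$ and then $q$ large. By tightness we may work on the event $\|\bX\|_2^2\le M$. Given $\omega$, the numbers $N_j$ of tokens in $\cC_j$ are independent Poisson variables with means $\lambda X_j$. Fix $\delta>0$. At most $4M/\delta^2$ indices have $X_j>\delta/2$, and Chebyshev's inequality controls $N_j$ for these. For the others, apply Markov's inequality to $N_j(N_j-1)2^{N_j-2}$, whose mean is $(\lambda X_j)^2e^{\lambda X_j}$. When $\delta\lambda\ge2$ this gives
\[\P(N_j>\delta\lambda\mid\omega)\le2\lambda^2X_j^2e^{-\delta\lambda/8}\,.\]
Summing over $j$, we get $\sup_j|N_j/\lambda-X_j|\le\delta$ with probability close to $1$ for large $\lambda$.

The expected number of tokens that share a component with another token is at most $\lambda^2M$. For large $q$, these tokens have distinct colors with probability close to $1$. In that case $\mathbf Y$ is the decreasing rearrangement of $(\lambda^{-1}N_j\one_{\{N_j\ge2\}})_j$, so $\|\mathbf Y-\bX\|_\infty\le\delta+1/\lambda$. This proves the claim.

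Now fix $\lambda$, $q$ and $\theta>0$. Let $\cB$ consist of the cores for which the maximum in~\eqref{eq:nohub} exceeds $\theta$, together with all configurations that contain a new edge. Then $\P(\omega_0\in\cB)\to0$. Let $\eta\notin\cB$, and let $e=xy\notin\eta$ be an original edge. Adding $e$ to $\eta\cup\sigma$ can change $F$ only if the component of $x$ in the original graph carries a token. This has probability at most $\theta+\lambda\theta$, so $h$ is $(1+\lambda)\theta$-Lipschitz off $\cB$.

As $\theta$ is arbitrary, $\cL\to0$, and Theorem~\ref{thm:1} gives $\var(\E[F\mid\omega_0])\to0$. Together with the claim, this proves the first assertion. For the second, the pair is tight in $\ell^2\times\ell^2$, and the first assertion identifies its limit.\qed

\subsection{Dense graphs: proof of Corollary~\ref{cor:dense}}
We verify~\eqref{eq:nohub}. By~\eqref{eq:core}, the matrix $P_0=(p_{0,xy})$ has entries at most $D/n$ and, for large $n$, norm at most $1-\epsilon/2$. Thus $\|P_0^j\one\|_\infty\le D(1-\epsilon/2)^{j-1}$ for $j\ge1$. Counting paths, the core cluster $\cC_0(x)$ of any vertex has expected size at most $\chi:=1+2D/\epsilon$.

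The tree-graph inequality of Aizenman and Newman~\cite{AN} states that such a uniform bound implies $\E|\cC_0(x)|^3\le3\chi^5$. Summing over $x$, the clusters $T$ of $\omega_0$ satisfy
\[\E\sum_T|T|^4=O(n\epsilon^{-5})=o\big((n^{1/3}/\epsilon)^4\big)\,.\]
Hence $\epsilon n^{-1/3}\max_T|T|\to0$ in probability.

Fix the core and one of its clusters $T$, and expose the sprinkled edges that do not touch $T$. The components $T'$ of $\omega$ with $T$ deleted satisfy $\sum_{T'}|T'|^2\le n^{4/3}\|\bX\|_2^2$. Each of them is joined to $T$ with conditional probability at most $|T||T'|\epsilon D/n$. By Markov's inequality, for $v\in T$ and every $M$,
\[\P\big(|\cC(v)|\ge\theta n^{2/3}\mid\omega_0\big)\le\P\big(\|\bX\|_2^2>M\mid\omega_0\big)+\frac{|T|\,(1+\epsilon DMn^{1/3})}{\theta n^{2/3}}\,.\]
For fixed $M$, the last term tends to $0$ in probability, uniformly in $T$. The first term on the right does not depend on $T$, and by tightness its expectation is small for large $M$. This gives~\eqref{eq:nohub}.\qed

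\end{document}
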